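\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\RS}{\hat\C}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\loctitle}[1]{\medskip\noindent\textbf{#1}}

\title[Position and size of the biggest Siegel disks]{All biggest bounded type Siegel disks stick to all critical points, and no Siegel disk exceeds Buff's bound}
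\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the monic polynomials of degree $d$ that fix $0$ with rotation number $\theta$. When $\theta$ has bounded type, we prove that every polynomial maximizing the conformal radius of the Siegel disk has all its critical points on the boundary of that disk. For every irrational $\theta$, we prove the upper bound on this radius conjectured by Buff, whose exponent is optimal. As an application of the method, we prove Douady's conjecture for rational maps: the rotation number of any Siegel disk or Herman ring is a Bruno number.
\end{abstract}

\maketitle
\tableofcontents

\section{Definitions and main result}

\subsection{Statement}

Let $U\subsetneq\C$ be a simply connected domain containing $0$, and let $\phi:\D\to U$ be a conformal isomorphism fixing $0$. The \emph{conformal radius} of $U$ is $\rad U=|\phi'(0)|$. We write $\D_s=\{|z|<s\}$.

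Fix $d\geq2$ and an irrational number $\theta$, and put $\rho=e^{2\pi i\theta}$. Let $\cP[\theta]$ be the set of polynomials
\[P(z)=\rho z+a_2z^2+\dots+a_{d-1}z^{d-1}+z^d.\]
If $P$ is linearizable at $0$, we write $\Delta(P)$ for its Siegel disk and $\rad(P)=\rad\Delta(P)$. Otherwise $\rad(P)=0$. With $p_n/q_n$ the approximants of $\theta$ (so $q_0=1$), the \emph{Bruno sum} is
\[B(\theta)=\sum_{n\geq0}\frac{\log q_{n+1}}{q_n},\]
and $\theta$ is a \emph{Bruno number} if this sum is finite.

The following statement combines results of Shishikura, Zhang \cite{Zh} and Ch\'eritat \cite{Ch}. See \cite[Sections 1.1 and 2.1]{BCR} for this form of it.

\begin{theorem}\label{thm:known}
Let $\theta$ have bounded type. For all $P\in\cP[\theta]$, the boundary $\partial\Delta(P)$ is a Jordan curve containing a critical point. The conformal map $\D\to\Delta(P)$ fixing $0$ with positive derivative extends to a homeomorphism $\ov\D\to\ov\Delta(P)$, which depends continuously on $P$ for the uniform topology.
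\end{theorem}

For such $\theta$, let $I_{d-1}$ be the set of $P\in\cP[\theta]$ with all critical points on $\partial\Delta(P)$. Our starting point is the following result.

\begin{theorem}[Buff, Ch\'eritat and Roesch \cite{BCR}]\label{thm:BCR}
If $\theta$ has bounded type, then some maximizer of $\rad$ on $\cP[\theta]$ belongs to $I_{d-1}$.
\end{theorem}

These authors ask whether all maximizers belong to $I_{d-1}$. They also recall a conjecture of Buff \cite{BC2} which predicts how small the maximum must be. It was proved for $d=2$ in \cite{BC1}, after Yoccoz \cite{Yo}, and for some special families in \cite{BC2}. We settle both questions.

\begin{maintheorem}
Let $d\geq2$.
\begin{enumerate}
\item If $\theta$ has bounded type, then $\rad$ attains its maximum on $\cP[\theta]$, and every maximizer belongs to $I_{d-1}$.
\item There is a constant $C_d$ such that for every irrational $\theta$ and every $P\in\cP[\theta]$,
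\[\rad(P)\leq C_d\,e^{-B(\theta)/(d-1)}\dist(0,\crit P).\]
In particular $\sup_{\cP[\theta]}\rad\leq C_d\,e^{-B(\theta)/(d-1)}$.
\end{enumerate}
\end{maintheorem}

The last inequality holds because the product of the critical points has modulus $1/d$. The factor $1/(d-1)$ cannot be increased. Indeed, by \cite{BC2},
\begin{equation}\label{eq:sym}
\log\rad(\rho z+z^d)=-\frac{B((d-1)\theta)}{d-1}+O(1),
\end{equation}
and for $\theta=1/(N+\frac{\sqrt5-1}2)$ both $B(\theta)$ and $B((d-1)\theta)$ equal $\log N+O(1)$.

\subsection{Application}

Douady \cite{Do} conjectured that a rational map of degree at least $2$ has no Siegel disk with a non-Bruno rotation number. Yoccoz \cite{Yo} proved this for quadratic polynomials, and Geyer \cite{Ge} for saturated polynomials. Recently Dudko, Luo and Zhang \cite{DLZ} proved it for all polynomials, by combining Theorem~\ref{thm:BCR} with a priori bounds on $I_{d-1}$. The key estimate stated in their introduction gives the coefficients of the Bruno terms up to bounded factors, and they record the rational case as conjectural.

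Part (2) gives an independent proof of the polynomial case, without renormalization. With one more lemma, the same proof yields the whole conjecture.

\begin{theorem}\label{thm:rat}
The rotation number of a periodic Siegel disk of a rational map of degree at least $2$ is a Bruno number.
\end{theorem}

\begin{corollary}
An irrationally indifferent cycle of such a map is linearizable if and only if its rotation number is a Bruno number. The rotation number of any of its Herman rings is a Bruno number.
\end{corollary}

\begin{proof}
The Bruno condition implies linearizability \cite{Br}. Shishikura's surgery \cite{Sh} turns a rational map with a Herman ring into a rational map of degree at least $2$ with a Siegel disk of the same rotation number.
\end{proof}

\subsection{Origin of the ideas}

For part (1), we take from \cite{BCR} the use of curves defined by critical relations, along which $\log\rad$ is harmonic. A pluripotential approach to Theorem~\ref{thm:BCR} is suggested there and credited to Dujardin. What we add is a local argument that needs no rigidity theorem, and the polynomial convexity of the marked version of $I_{d-1}$.

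The proofs of part (2) and Theorem~\ref{thm:rat} are a quantitative version of Epstein's proof of the Fatou--Shishikura inequality \cite{Ep}, which rests on Thurston's contraction principle \cite{DH}. The operator $\mathrm{id}-f_*$, the polar parts we use and the balance of mass come from \cite{Ep}. The plan of gaining one term of the Bruno sum at each approximant, by comparing conformal radii, comes from \cite{BC1}. The new point is that a quadratic differential which is only almost invariant forces the existence of a large almost invariant disk.

\section{Proof of the main theorem}

\subsection{Preliminary results on \texorpdfstring{$I_{d-1}$}{I(d-1)}}

In this subsection $\theta$ has bounded type and $d\geq3$. We mark the critical points, using the manifold
\[\Lambda=\Big\{\lambda=(c_1,\dots,c_{d-1})\in\C^{d-1}\ ;\ d\prod(-c_j)=\rho\Big\}\]
of dimension $d-2$. Define $P_\lambda\in\cP[\theta]$ by $P_\lambda'=d\prod(z-c_j)$, and write $\Delta(\lambda)=\Delta(P_\lambda)$ and $\rad(\lambda)=\rad(P_\lambda)$. Let $Z$ be the set of $\lambda$ with $P_\lambda\in I_{d-1}$. It is closed by Theorem~\ref{thm:known}. It is bounded because a connected filled Julia set of a monic polynomial has diameter at most $4$.

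\begin{lemma}\label{lem:local}
Let $\psi$ be smooth and strictly plurisubharmonic near $\lambda_0\in\Lambda$. If $\Psi=\psi+\log\rad$ has a local maximum at $\lambda_0$, then $\lambda_0\in Z$.
\end{lemma}

\begin{proof}
Let $J$ be the set of indices $j$ with $c_j\in\partial\Delta(\lambda_0)$, and suppose $|J|\leq d-2$. Take a small closed ball $\mathcal B$ around $\lambda_0$. By Theorem~\ref{thm:known}, only critical points with index in $J$ can lie on $\partial\Delta(\lambda)$ for $\lambda\in\mathcal B$. After subtracting a small multiple of $\|\lambda-\lambda_0\|^2$ from $\psi$, we may assume $\mu:=\max_{\partial\mathcal B}\Psi<\Psi(\lambda_0)$.

Consider the analytic sets $\mathcal V\subset\Lambda$ defined by $n\geq0$ equations of the form $P_\lambda^a(c_j)=P_\lambda^b(c_j)$ with $a\neq b$, one for each of $n$ distinct indices $j\in J$, and such that $\Psi>\mu$ somewhere on $\mathcal V\cap\mathcal B$. Choose one with $n$ maximal. The maximum of $\Psi$ on $\mathcal V\cap\mathcal B$ is attained at a point $\lambda_1$ interior to $\mathcal B$.

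Some $c_i$ with $i\in J$ lies on $\partial\Delta(\lambda_1)$. It is not preperiodic, so $i$ is not one of the $n$ indices. Hence $n\leq d-3$, and $\mathcal V$ has positive dimension at $\lambda_1$. Take a nonconstant holomorphic map $t\in\D\mapsto\lambda(t)\in\mathcal V\cap\mathcal B$ with $\lambda(0)=\lambda_1$, along which $\Psi>\mu$. Since $n$ is maximal, $c_i$ is not preperiodic for any $t$.

The orbit of $c_i$, together with $0$ and $\infty$, therefore undergoes a holomorphic motion. By the $\lambda$-lemma \cite{MSS}, so does its closure. For each $t$ we obtain an invariant Jordan curve through $c_i$ that surrounds $0$. Its interior is forward invariant by the maximum principle, so it lies in $\Delta(\lambda(t))$. Thus $c_i\in\partial\Delta(\lambda(t))$ for all $t$. The orbit of $c_i$ is then equidistributed for the harmonic measure at $0$, which gives
\[\log\rad(\lambda(t))=\lim_{N\to\infty}\frac1N\sum_{a<N}\log|P_{\lambda(t)}^a(c_i)|.\]
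This is a bounded limit of harmonic functions of $t$, hence harmonic. So $\Psi(\lambda(t))$ is subharmonic and not constant, yet it has a maximum at $t=0$. This is a contradiction.
\end{proof}

\begin{lemma}[Polynomial convexity]\label{lem:hull}
Let $\lambda_*\in\Lambda$. If $|H(\lambda_*)|\leq\max_Z|H|$ for every polynomial $H$ on $\C^{d-1}$, then $\lambda_*\in Z$.
\end{lemma}

\begin{proof}
Evaluation at $\lambda_*$ extends to a continuous linear form $\operatorname{ev}$ on the closure $\mathcal A$ of the polynomials in $C(Z)$. Fix $j$. For $\lambda\in Z$, let $\gamma_\lambda:\ov\D\to\ov\Delta(\lambda)$ be the conformal homeomorphism sending $0$ to $0$ and $1$ to $c_j$. By Theorem~\ref{thm:known}, $\Gamma(\zeta)=(\lambda\mapsto\gamma_\lambda(\zeta))$ defines a continuous map $\Gamma:\ov\D\to C(Z)$, holomorphic on $\D$, with $\Gamma(0)=0$.

Now $\Gamma(\rho^n)$ is the polynomial $\lambda\mapsto P_\lambda^n(c_j)$. By density and Cauchy's formula, $\Gamma$ takes its values in $\mathcal A$. So $\gamma=\operatorname{ev}\circ\Gamma$ is continuous on $\ov\D$ and holomorphic on $\D$, with $\gamma(0)=0$ and $\gamma(\rho^n)=P^n_{\lambda_*}(c_j)$. It follows that $\gamma(\rho\zeta)=P_{\lambda_*}(\gamma(\zeta))$ on $\ov\D$.

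As $\gamma(1)=c_j\neq0$, the set $\gamma(\D)$ is a bounded invariant domain containing $0$. Hence it lies in $\Delta(\lambda_*)$, and $c_j=\gamma(1)\in\partial\Delta(\lambda_*)$.
\end{proof}

\subsection{Preliminary results on almost invariant disks}\label{sec:disks}

From here on $\theta$ is any irrational number. We prepare part (2) and Theorem~\ref{thm:rat} together. So $f$ is a map of degree $d\geq 2$ with $f(0)=0$, $f'(0)=\rho$ and a Siegel disk $\Delta$ at $0$, and we are in one of two cases. In each we fix an integer $m$ and a radius $R$, and put $E=\RS\setminus\D_R$.

\begin{enumerate}
\item[(P)] $f$ is a polynomial, rescaled so that $\dist(0,\crit f)=1$, and $m=d-1$. Constants, denoted by $C$, depend only on $d$.

The polynomials $f$ with $f(0)=0$ and $f'=\rho\prod_{j=1}^{d-1}(1-t_jz)$, where $|\rho|=1$ and $\max|t_j|=1$, form a compact family and all have degree at least $2$. So we can choose $R\in[1,C]$ with $|f(z)|>8R$ for $R\leq|z|\leq2R$. Since $\Delta$ is exhausted by a continuous family of invariant disks, $\Delta\subset\D_R$.

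\item[(R)] $f$ is a rational map with $f(\infty)=0$, and $m=2d-1$. Constants may depend on $f$.

Here $\Delta$ is bounded. We take $R$ so large that $\Delta\subset\D_R$ and $f(E)\subset\D_{r_0}$, where $r_0=\rad\Delta/C_m$. The number $C_m$ depends only on $m$ and is specified after Lemma~\ref{lem:Q}.
\end{enumerate}

\begin{definition}
Let $0<\delta\leq1$. A \emph{$\delta$-disk} is a simply connected domain $U$ with $0\in U\subset\D_R$ that contains a simply connected domain $U'\ni0$ with
\[f(U')\subset U\quad\text{and}\quad\rad U'\geq e^{-\delta}\rad U.\]
We let $r(\delta)$ be the supremum of the conformal radii of the $\delta$-disks.
\end{definition}

The function $r$ is nondecreasing and $\rad\Delta\leq r(\delta)\leq R$. Small round disks show that $r(\delta)\geq\delta/C$. Our goal is the following estimate.

\begin{proposition}\label{prop:gain}
For all $n\geq0$,
\[\log r(1/q_n)-\log r(1/q_{n+1})\geq\kappa\,\frac{\log q_{n+1}}{m\,q_n}-C\,\frac{\log 2q_n}{q_n},\]
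where $\kappa=1$ in case \textup{(P)} and $\kappa=1/50$ in case \textup{(R)}.
\end{proposition}

Fix $n$ and put
\[q=q_n,\qquad\eps=1/q_{n+1},\qquad k=mq,\]
so that $|\rho^q-1|\leq2\pi\eps$. Powers of $q$ are harmless, so \emph{we write $x\lesssim y$, or $x=O^*(y)$, when $|x|\leq(2q)^Cy$}. Since $r$ is monotone, we may assume that
\[\eps\leq(2q)^{-A}\]
for a constant $A$ as large as we wish. The implicit constants will not depend on $A$.

Fix an $\eps$-disk $U$ with $\rad U\geq\rad\Delta$, and write simply $r=\rad U$. Let $\phi:\D\to U$ and $\phi_1:\D\to U'$ be the conformal maps fixing $0$ with positive derivative. Both $\phi^{-1}\circ\phi_1$ and $\bar\rho\,\phi^{-1}\circ f\circ\phi_1$ are self-maps of $\D$ that fix $0$ with derivative in $[e^{-\eps},1]$. By the Schwarz--Pick lemma they are within $2\eps/(1-|\zeta|)$ of the identity. By Rouch\'e's theorem, $h=\phi^{-1}\circ f\circ\phi$ and its inverse branch fixing $0$ are defined for $|\zeta|\leq1-\frac1{10q}$, and there
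\begin{equation}\label{eq:h}
h(\zeta)=\rho\zeta+O^*(\eps),\qquad h^{-1}(\zeta)=\bar\rho\zeta+O^*(\eps).
\end{equation}
We use Koebe's distortion theorem freely. For $(2q)^{-C/q}\leq|\zeta|\leq1-\frac1{10q}$, both $|\phi(\zeta)|$ and $|\phi'(\zeta)|$ are $\lesssim r$ and $\gtrsim r$. The images of two circles in this range, whose radii differ by $\gtrsim1$, are at distance $\gtrsim r$.

For a meromorphic quadratic differential $Q$, let $f_*Q=\sum g^*Q$, where $g$ runs over the inverse branches of $f$. If $Q$ has at most a simple pole at a point, then this point contributes at most a simple pole to $f_*Q$. It contributes none if $Q$ is holomorphic there and the point is not critical. We use the coordinate $u=1/z$, and regard polynomials in $u$ as functions on $\RS$.

\begin{lemma}[An almost invariant differential]\label{lem:Q}
There are a polynomial $F(u)$ of degree at most $k$ with $F(0)=0$, and radii $s_j=s_0e^{j/q}$ for $j\in[0,5]$, with the following properties. Put
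\[Q=F\,\frac{dz^2}{z^2}=F\,\frac{du^2}{u^2},\qquad D_j=\phi(\D_{s_j}),\qquad Y_j=\RS\setminus D_j.\]
\begin{enumerate}[\upshape(a)]
\item $(2q)^{-C/q}\leq s_0<s_5\leq1-\frac1{2q}$, where $C$ depends only on $m$.
\item For some $b\neq0$ and some integer $k'\in[q,k]$, we have for $s_0\leq|\zeta|\leq s_5$
\[\phi^*Q=b\,\zeta^{-k'}(1+\chi(\zeta))\frac{d\zeta^2}{\zeta^2},\qquad|\chi|,\ |\zeta\chi'|\leq\frac1{100}.\]
Moreover $|F|\geq1$ on $\ov D_5\setminus D_0$, and $|F|\lesssim1$ on $Y_0$.
\item There are a polynomial $F_1(u)$ and numbers $e_0$ and $v$, with $0<|v|\leq C$, such that
\[Q-f_*Q=\Big(F_1+e_0\frac v{v-z}\Big)\frac{dz^2}{z^2},\qquad|e_0|\lesssim\eps,\qquad|F_1|\lesssim\frac{\eps r}{|z|}\ \text{ on }Y_0.\]
\item In case \textup{(R)}, $F'(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(b_1,\dots,b_m)\in\C^m$, put
\[\sigma=\sum_{i=1}^mb_i\zeta^{-iq}\frac{d\zeta^2}{\zeta^2},\qquad(\phi^{-1})^*\sigma=\Sigma(z)\frac{dz^2}{z^2}.\]
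Let $F$ be the principal part of $\Sigma$ at $z=0$. It depends linearly on the $b_i$. Away from $0$, the poles of $f_*Q$ are simple and lie at $\infty$ or at critical values.

In case (P), let $v$ be the image of a critical point of modulus $1$, or $v=1$ if this image is $0$. At most $d-2$ critical values lie outside $\{0,v,\infty\}$. In case (R), let $v$ be a critical value other than $0$ and $\infty$, or $v=1$ if there is none. At most $2d-3$ critical values lie outside $\{0,v,\infty\}$, and we also impose (d). In both cases at most $m-1$ linear conditions are needed to make $f_*Q$ holomorphic outside $\{0,v,\infty\}$. We choose a solution with $\max|b_i|=1$.

Cauchy's formula on $\phi(\{|\zeta|=1-\frac1{4q}\})$ bounds the holomorphic part $\Sigma-F$. This gives
\begin{equation}\label{eq:expansion}
\phi^*Q=\Big(\sum_{i=1}^mb_i\zeta^{-iq}+H(\zeta)\Big)\frac{d\zeta^2}{\zeta^2},\qquad|H|\leq(2q)^{C_0}\ \text{ for }|\zeta|\leq1-\frac1{2q},
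\end{equation}
where $C_0$ depends only on $m$.

Put $x=-q\log|\zeta|$ and $L=C_1\log2q$. Consider the affine functions $\log|b_i|+ix$ and the constant function $C_0\log2q$. They have distinct integer slopes, and their maximum has at most $m$ corners. Among $m+1$ consecutive intervals of length $3L$ starting at $x=1+C_0\log2q$, one has no corner in its interior. On its middle third, one of the functions exceeds all the others by at least $L$. It is not the constant one, since $\max|b_i|=1$.

So on the corresponding annulus, one term $b\zeta^{-k'}$ has modulus at least $e^L$, and the relative error $\chi$ is at most $me^{-L}$. Take $C_1$ large in terms of $m$, and place the radii $s_j$ in the middle of this annulus. Cauchy's estimates, the inequality $|\phi/\zeta\phi'|\geq1/(4q)$ and the maximum principle on $Y_0$ then give (a) and (b).

It remains to prove (c). The differential $Q-(\phi^{-1})^*\sigma$ has at most a double pole at $0$, and the leading coefficient of a double pole does not depend on the coordinate. The other preimages of $0$ contribute at most a simple pole to $f_*Q$. Hence, up to a simple pole at $0$, the differential $Q-f_*Q$ agrees with
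\[(\phi^{-1})^*\big(\sigma-(h^{-1})^*\sigma\big)=:\Sigma_1(z)\frac{dz^2}{z^2}.\]
By \eqref{eq:h} and $|\rho^q-1|\leq2\pi\eps$, we have $|\Sigma_1|\lesssim\eps$ on $\phi(\{|\zeta|=s_0e^{-1/q}\})$. Let $F_1$ and $e_0$ be the principal part and the constant term of $\Sigma_1$. Their bounds follow from Cauchy's formula on this curve and the maximum principle for $zF_1$ on $Y_0$. The two sides of the identity in (c) differ by a quadratic differential with at most three poles, all simple, so they are equal.
\end{proof}

By (a) and Koebe's theorem, $D_0$ contains $\D_{r/C_m}$ for some $C_m$ depending only on $m$. This is the constant used in case (R), so in that case $f(E)\subset D_0$.

\begin{lemma}[Almost no cancellation]\label{lem:mass}
Let $\omega=\arg(f^*Q/Q)\in(-\pi,\pi]$. For every $j\in[0,5]$,
\begin{equation}\label{eq:mass}
\int_{Y_j\cap f^{-1}(D_j)}|Q|+\int_{f^{-1}(Y_j)}(1-\cos\omega)|Q|\lesssim\eps.
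\end{equation}
If $V\subset Y_0$ is a measurable set on which $|z|\gtrsim1$, then
\begin{equation}\label{eq:expand}
\int_{f^{-1}(V)}|Q|\leq\int_V|Q|+O^*(\eps),\qquad\int_{f^{-1}(V)}\big(|Q|-|f^*Q|\big)_+\lesssim\eps.
\end{equation}
\end{lemma}

\begin{proof}
Write $Y=Y_j$, $D=D_j$, $\nabla=Q-f_*Q$ and $\nu=\bar Q/|Q|$. By \eqref{eq:h} and \eqref{eq:expansion}, the set $D\setminus f^{-1}(D)$ has $|Q|$-mass $O^*(\eps)$. Therefore
\[\int_{f^{-1}(Y)}|Q|+\int_{Y\cap f^{-1}(D)}|Q|=\int_Y|Q|+O^*(\eps).\]
On the other hand, a change of variables gives
\[\int_{f^{-1}(Y)}\cos\omega\,|Q|=\re\int_Y\nu f_*Q=\int_Y|Q|-\re\int_Y\nu\nabla.\]
Subtracting, we see that \eqref{eq:mass} follows once we show that $\int_Y\nu\nabla=O^*(\eps)$.

Let $dM=dx\,dy/|z|^2$. Then $\nu\nabla=\frac{\bar F}{|F|}\big(F_1+e_0\frac v{v-z}\big)\,dM$, and $\int_Y|F_1|\,dM\lesssim\eps$. The function $\frac v{v-z}$ differs from the indicator of $\{|z|<|v|\}$ by a function whose $L^1(dM)$ norm is an absolute constant. Also, $Y$ differs from $\{|z|>r\}$ by a set of $dM$-measure $O^*(1)$. It thus suffices to bound the integral of $F/|F|$ over a round annulus centered at $0$.

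Write $F$ as a multiple of $u\prod(u-u_i)$. On the circle $|u|=s$, replace each factor $u-u_i$ by the larger of $u$ and $-u_i$. This changes $F/|F|$ by at most $2\sum\min(s/|u_i|,|u_i|/s)$. The new function has mean zero, because it contains a positive power of $u$. Integrating against $ds/s$, we get the bound $Ck$. This proves \eqref{eq:mass}.

On $V$ we have
\[\sum_g|g^*Q|-|Q|=\sum_g\big(|g^*Q|-\re\nu g^*Q\big)-\re\nu\nabla.\]
The integral of the sum on the right is $O^*(\eps)$ by \eqref{eq:mass}, and $\int_V|\nabla|\lesssim\eps$ by Lemma~\ref{lem:Q}(c). So the positive part of the left side has integral $O^*(\eps)$. It bounds $\sum_g(|g^*Q|-|Q|)_+$, and both claims in \eqref{eq:expand} follow.
\end{proof}

\begin{lemma}\label{lem:hole}
We have $|F|\lesssim\eps$ on $E$. In case \textup{(R)}, the same holds on a fixed disk around each pole of $f$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:poly}(b) below, it is enough to bound the $|Q|$-mass of these sets. In case (R), $E\subset Y_0\cap f^{-1}(D_0)$ has mass $O^*(\eps)$ by \eqref{eq:mass}. So does $f^{-1}(E)$, by \eqref{eq:expand}.

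In case (P), let $\mu(s)$ be the mass of $\{|z|\geq s\}$. The mean of $|F/u|$ over a circle increases with the radius, so $\mu(as)\leq\mu(s)/a$ for $a\geq1$. By \eqref{eq:expand} and the choice of $R$,
\[\tfrac12\mu(R)\leq\mu(R)-\mu(2R)\leq\mu(8R)+O^*(\eps)\leq\tfrac18\mu(R)+O^*(\eps).\qedhere\]
\end{proof}

Let $\dist_Q$ be the distance defined by the flat metric $|Q|^{1/2}$ on $\RS\setminus\{0\}$. In the rest of the paper, $0$ and $\infty$ refer to the coordinate $z$ unless stated otherwise, while Euclidean lengths, widths and disks refer to the coordinate $u$. We write
\[Q=\Phi\,du^2,\qquad f^*Q=\Phi_f\,du^2.\]
The next lemma is the heart of the proof. It rests on the fact that $f$ almost never contracts the flat metric, so that points which reach $E$ quickly must lie where $F$ is small.

\begin{lemma}[A large almost invariant disk]\label{lem:grow}
Let $\tau\geq\eps$. Assume that $|F|\leq\tau$ on $E$, and that $\dist_Q(z_0,\infty)\leq\sqrt\tau$ for every pole $z_0$ of $f$. Then
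\[r(1/q)\geq r\,\tau^{-1/k}(2q)^{-C/q}.\]
\end{lemma}

\begin{proof}
Put $M=K\tau$, where $K=(2q)^{C_2}$. The constant $C_2$ is chosen in Step~4, and the constants implicit in $\lesssim$ do not depend on it. If $M\geq1/2$, the claim holds because $U$ is a $1/q$-disk. So assume $M<1/2$.

\loctitle{Step 1.} Let $X$ be the component of $\{|F|\leq M\}$ that contains $E$, and let $S=\RS\setminus X$. Then $S$ is simply connected, and it contains $\ov D_5$ by Lemma~\ref{lem:Q}(b). Let $G_S$ be its Green function with pole at $0$. The maximum principle gives $\log(|F|/M)\leq kG_S$, so $G_S\geq\frac1k\log\frac1M$ on $\partial D_0$. Hence
\[\rad S\geq M^{-1/k}\rad D_0\geq r\,\tau^{-1/k}(2q)^{-C/q}.\]
We will show that $r(1/q)\geq\rad S$. Since $r(1/q)\geq1/(Cq)$, we may assume that $\rad S\geq1/(Cq)$. Then $|u|\lesssim1$ on $X$.

\loctitle{Step 2.} By Lemma~\ref{lem:poly}(a), $X$ has a connected neighborhood $X^+$ of width $\gtrsim1$ on which $|F|\leq2M<1$ and $|F'|\lesssim M$. In particular $X^+\subset Y_5$.

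Each point of $\partial X$ is the center of a disk of radius $\gtrsim1$ on which $|F|\geq M/2$. So there is a number $\ell_*$ with $\sqrt M\lesssim\ell_*\leq\sqrt M$ and $\ell_*\leq\dist_Q(\infty,\partial X)$. Let $\cN_\ell$ be the closed $\dist_Q$-ball of radius $\ell$ around $\infty$. By the Schwarz lemma $|F|\leq\tau R|u|$ on $E$, so $E\subset\cN_{2\sqrt\tau}$.

Let $x\in X\cap\ov\D_R$ be such that $f(x)\in X$. A disk of radius $\gtrsim1$ around $x$ lies in $X^+$ and is mapped into $X^+$. On it, $\Phi$ and $\Phi_f$ are holomorphic and $O^*(M)$. Indeed, $f$ stays bounded there in case (P), and $\Phi=F/u^2$ is a polynomial in case (R). So if $a=|\Phi(x)|-|\Phi_f(x)|>0$, then $|\Phi|-|\Phi_f|\geq a/2$ on a disk of radius $\gtrsim a/M$. Now \eqref{eq:expand} gives $a^3/M^2\lesssim\eps\leq M/K$. Thus
\begin{equation}\label{eq:pointwise}
|\Phi(x)|\leq|\Phi_f(x)|+O^*(MK^{-1/3}).
\end{equation}

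\loctitle{Step 3.} We claim that for some $\eta$ with $2\sqrt\tau\leq\eta\lesssim\sqrt M\,K^{-1/12}$,
\begin{equation}\label{eq:lift}
f^{-1}(\cN_\ell)\subset\cN_{\ell+\eta}\qquad\text{whenever }\ell+\eta<\ell_*.
\end{equation}
Let $f(z)\in\cN_\ell$. We may assume $z\notin E$. Take a shortest path from $\infty$ to $f(z)$; it lies in $X$. Lift it by $f$ to a path ending at $z$. The lift starts at a pole of $f$. If it meets $E$, discard the part before its last visit to $E$. We obtain a path in $\ov\D_R$ that starts in $\cN_{2\sqrt\tau}$.

Consider an initial subpath contained in $X$, and put $t=MK^{-1/6}\geq\tau$. Where $|F|>t$ we have $|\Phi|\gtrsim t$, so \eqref{eq:pointwise} gives $|\Phi|\leq(1+O^*(K^{-1/6}))|\Phi_f|$. These portions of the subpath have total flat length at most $\ell+O^*(\sqrt MK^{-1/6})$.

The set $\{|F|\leq t\}$ has at most $k$ components. Those contained in $X$ have flat diameter $O^*(\sqrt t)$. This follows from Lemma~\ref{lem:poly}(c), because $|\Phi|\leq R^2t$ on their part outside $E$, and $E$ has flat diameter at most $4\sqrt\tau$. Each time the subpath enters such a component, jump to its last visit to that component. There are at most $k$ jumps, so the endpoint of the subpath lies in $\cN_{\ell+\eta}$ for a suitable $\eta$ as above.

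In particular this endpoint is not on $\partial X$. So the whole path stays in $X$, and \eqref{eq:lift} follows.

\loctitle{Step 4.} For integers $j\geq1$ with $j\eta<\ell_*$, let $S_j$ be the component of $\RS\setminus\cN_{j\eta}$ that contains $0$. It is simply connected because $\cN_{j\eta}$ is connected. Using \eqref{eq:lift}, we have
\[S\subset S_{j+1}\subset S_j\subset\D_R,\qquad f(S_{j+1})\subset S_j.\]
The numbers $\log\rad S_j$ decrease and lie in an interval of length at most $C\log2q$. Since $\ell_*/\eta\gtrsim K^{1/12}$, we can choose $C_2$ so that there are more than $Cq\log2q+1$ of them. Then two consecutive ones differ by at most $1/q$. For that $j$, the domain $S_j$ is a $1/q$-disk containing $S$.
\end{proof}

\subsection{Proof}

\loctitle{Part (1).} For $d=2$ the space $\cP[\theta]$ is a point, and Theorem~\ref{thm:known} gives the claim. Let $d\geq3$. The product of the $c_j$ is constant on $\Lambda$, so Koebe's theorem gives
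\begin{equation}\label{eq:decay}
\rad(\lambda)\leq4\min|c_j|\leq C\|\lambda\|^{-1/(d-2)}.
\end{equation}
Hence the continuous function $\rad$ attains its maximum. Let $\lambda_*$ be any maximizer, and let $H$ be a polynomial on $\C^{d-1}$. For $a,t>0$ put
\[\psi_t=a\log\big(|H|^2+t(1+\|\lambda\|^2)\big).\]
This function is smooth and strictly plurisubharmonic. Fix $a$ small in terms of $d$ and $\deg H$. By \eqref{eq:decay}, $\psi_t+\log\rad$ tends to $-\infty$ at infinity in $\Lambda$. So it has a maximum, and by Lemma~\ref{lem:local} this is attained at some $\lambda_t\in Z$. Since $\rad(\lambda_t)\leq\rad(\lambda_*)$, we get
\[\psi_t(\lambda_*)\leq\psi_t(\lambda_t)\leq\max_Z\psi_t.\]
Letting $t\to0$ gives $|H(\lambda_*)|\leq\max_Z|H|$. By Lemma~\ref{lem:hull}, $\lambda_*\in Z$.\qed

\loctitle{Part (2).} We may assume that $P$ has a Siegel disk. Rescale it to be in case (P); this does not change $\rad(P)/\dist(0,\crit P)$. The only pole of $f$ is $\infty$. By Lemma~\ref{lem:hole}, Lemma~\ref{lem:grow} applies with $\tau=(2q)^C\eps$. Taking the supremum over $U$ proves Proposition~\ref{prop:gain} in case (P).

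Now sum the proposition over $n$. The left sides telescope, and $\rad\Delta\leq r(\delta)\leq R$ for all $\delta$. The series $\sum\log(2q_n)/q_n$ is bounded by an absolute constant, because the $q_n$ grow at least as fast as the Fibonacci numbers. We obtain
\begin{equation}\label{eq:final}
\kappa\,\frac{B(\theta)}m\leq\log R-\log\rad\Delta+C.
\end{equation}
With $\kappa=1$ and $m=d-1$, this is part (2).\qed

\section{Proof of the application}

After passing to an iterate, we may assume that the Siegel disk is fixed. Its center is not critical, so it has another preimage. A M\"obius conjugacy then puts us in case (R). We keep the notation of Section~\ref{sec:disks}. What is missing to apply Lemma~\ref{lem:grow} is the following.

\begin{lemma}\label{lem:poles}
In case \textup{(R)}, if $A$ is large enough, every pole $z_0$ of $f$ satisfies $\dist_Q(z_0,\infty)\leq\eps^{1/100}$.
\end{lemma}

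Granting this, Lemmas~\ref{lem:hole} and~\ref{lem:grow} with $\tau=\eps^{1/50}$ prove Proposition~\ref{prop:gain} in case (R). Then \eqref{eq:final} shows that $B(\theta)<\infty$, which proves Theorem~\ref{thm:rat}.

The idea for the lemma is this. If $z_0$ were far from $\infty$, a horizontal line of $Q$ would separate them. Its iterates would be almost horizontal, with rotated ends, and one of them would have to cross it.

\begin{proof}[Proof of Lemma~\ref{lem:poles}]
Here $\Phi$ is a polynomial in $u$. Since $r\geq\rad\Delta$, we have $|u|\leq C$ on $Y_0$. So $|\Phi|\geq1/C$ on $Y_0\setminus Y_5$, while $\Phi$ and $\Phi'$ are $O^*(1)$ on $Y_0$ by Lemma~\ref{lem:poly}(a). For $t<1/C$, a component of $\{|\Phi|\leq t\}$ that meets $Y_0$ lies in the interior of $Y_5$. By Lemma~\ref{lem:poly}(c), it contains a zero of $\Phi$ and has flat diameter $O^*(\sqrt t)$. Let $\xi$ denote the flat distance to the set of zeros. It follows that for $x\in Y_0$,
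\begin{equation}\label{eq:xi}
|\Phi(x)|\gtrsim\min(\xi(x)^2,1).
\end{equation}

The flat metric on the $u$-plane is complete, and its cone angle at a zero of order $n$ is $(n+2)\pi$. So it is CAT(0): geodesics are unique, and local geodesics are geodesics (see \cite{St,BH}). Measure arcs of $\partial Y_j$ by their angle in the coordinate $\zeta$. By Lemma~\ref{lem:Q}(b), an arc of angle $\beta$ has total geodesic curvature between $k'\beta/3$ and $k'\beta$, and each $Y_j$ is strictly convex.

Put $\ell=\eps^{1/100}$ and suppose that $\dist_Q(z_0,\infty)>\ell$. Below we use repeatedly that a positive power of $\eps$ absorbs any given factor $(2q)^C$ when $A$ is large.

\loctitle{Step 1: a separating strip.} Let $X_1\ni\infty$ and $X_2\ni z_0$ be the components of $\{|\Phi|\leq\sqrt\eps\}$ containing these points. They lie in the interior of $Y_5$ and have flat diameter $O^*(\eps^{1/4})$. By Lemmas~\ref{lem:hole} and~\ref{lem:poly}(d), each contains at least $100m$ zeros of $\Phi$, if $A$ is large.

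The geodesic from $\infty$ to $z_0$ consists of at most $k$ straight segments. One of them has length at least $\ell/k$. Multiply $Q$ by a constant of modulus $1$ to make this segment vertical. At most $3k$ horizontal trajectories issue from the zeros, and each meets the segment at most once. So they miss an open subsegment of length $4w$, where $w=\ell/(16k^2)$.

The horizontal lines through this subsegment fill an isometrically embedded strip $\R\times(-2w,2w)$ without zeros. Let $T=\R\times[-w,w]$ be its middle part. Each line in $T$ meets the geodesic exactly once, so it separates $\infty$ from $z_0$. It is at distance at least $w$ from these two points and from the zeros. Hence it separates $X_1$ from $X_2$.

By strict convexity, each line in $T$ crosses $\partial Y_4$ transversally, at exactly two points. So $T\cap\partial Y_4$ consists of two arcs along which the tangent is never horizontal. Each has total curvature at most $\pi$, hence angle at most $3\pi/q$.

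Let $\gamma_0$ be the part of the central line of $T$ that lies in $Y_4$, and let $\phi(\zeta_1)$, $\phi(\zeta_2)$ be its ends. It cuts $Y_4$ into two pieces. If a piece contains $n$ zeros and its boundary arc has angle $\beta$, the Gauss--Bonnet formula gives $\pi n\leq k'\beta$. Since $n\geq100m$ and $k'\leq mq$,
\begin{equation}\label{eq:arcs}
\text{both arcs between $\zeta_1$ and $\zeta_2$ have angle at least }100\pi/q.
\end{equation}

\loctitle{Step 2: pointwise estimates.} We claim that if $x\in Y_3$ and $\xi(x)\geq w/(10q)$, then
\begin{equation}\label{eq:angle}
(1-\eps^{1/4})|\Phi(x)|\leq|\Phi_f(x)|\lesssim1,\qquad|\omega(x)|\lesssim(\eps/\ell^6)^{1/4}.
\end{equation}
By \eqref{eq:xi}, $|\Phi|\gtrsim\ell^2$ on a disk of radius $\gtrsim\ell^2$ around $x$. If $f(x)\in D_1$, then such a disk can be taken inside $Y_2\cap f^{-1}(D_2)$. Its mass is $\gtrsim\ell^6$, contrary to \eqref{eq:mass}. So $f(x)\in Y_1$.

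Thus a disk of radius $\gtrsim1$ around $x$ lies in $Y_0$ and is mapped into $Y_0$. On a slightly smaller disk, $\Phi$, $\Phi_f$ and their derivatives are $O^*(1)$. As in the proof of \eqref{eq:pointwise}, \eqref{eq:expand} gives $|\Phi(x)|\leq|\Phi_f(x)|+O^*(\eps^{1/3})$. This proves the first claim.

Consequently $e^{i\omega}$ has Lipschitz constant $O^*(\ell^{-2})$ on a disk of radius $\gtrsim\ell^2$ around $x$. So $|\omega|\geq|\omega(x)|/2$ on a disk of radius $\gtrsim|\omega(x)|\ell^2$. Then \eqref{eq:mass} gives $\omega(x)^4\ell^6\lesssim\eps$, which is the second claim.

\loctitle{Step 3: iterating the chord.} We construct horizontal segments $\gamma_j$, for $0\leq j\leq q$, such that
\begin{itemize}
\item $\xi\geq w(1-\frac j{4q})$ on $\gamma_j$;
\item the ends of $\gamma_j$ are within $j\eps^{1/6}$ of $\rho^j\zeta_1$ and $\rho^j\zeta_2$ in the coordinate $\zeta$.
\end{itemize}
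Suppose $\gamma_j$ is given. By convexity it lies in $Y_{7/2}$. It is a geodesic, so its flat length is $O^*(1)$, and by \eqref{eq:xi} its Euclidean length is $O^*(1/\ell)$. By \eqref{eq:angle}, the curve $f(\gamma_j)$ has flat length $O^*(1/\ell)$ and makes an angle $O^*((\eps/\ell^6)^{1/4})$ with the horizontal. Its total vertical variation is therefore $O^*(\eps^{0.225})$, hence at most $\eps^{1/5}$.

Let $x\in\gamma_j$ and $a=w(1-\frac j{4q})-\frac w{10q}$. The flat ball of radius $a$ around $x$ lies in $Y_3$, and \eqref{eq:angle} holds on it. So a path from $f(x)$ of flat length less than $(1-\eps^{1/4})a$ lifts to a path from $x$ inside this ball. It cannot end at a zero of $\Phi$, because $\Phi_f\neq0$ on the ball. Thus $\xi\geq(1-\eps^{1/4})a$ on $f(\gamma_j)$.

This is much larger than $\eps^{1/5}$. We can therefore move the points of $f(\gamma_j)$ vertically, by at most $\eps^{1/5}$, to obtain a horizontal segment $\gamma_{j+1}$. It has the first property by the above, and the second by \eqref{eq:h}.

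\loctitle{Step 4: a crossing.} Let $\beta$ be the angle of the shorter arc in \eqref{eq:arcs}. The numbers $\rho^j$ with $0\leq j<q$ approximate all the $q$-th roots of unity to within $2\pi\eps$. So we can choose $j$ with $\arg\rho^j$ within $2\pi/q$ of $\beta/2$.

Then $\rho^j\zeta_1$ and $\rho^j\zeta_2$ lie on different arcs, at angular distance more than $3\pi/q$ from both $\zeta_1$ and $\zeta_2$. By Step~1, their images under $\phi$ lie outside $T$, on opposite sides of its central line. The ends of $\gamma_j$ are within flat distance $O^*(\eps^{1/6})<w$ of these two points. So $\gamma_j$ crosses the central line. This is impossible, since both are horizontal and avoid the zeros.
\end{proof}

\section{Auxiliary statements}

We collect here the classical facts on polynomials used above. Statement (a) is a form of Pommerenke's version of Markov's inequality \cite{Po}. In this section $C$ is an absolute constant.

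\begin{lemma}\label{lem:poly}
Let $G$ be a nonconstant polynomial of degree at most $k$.
\begin{enumerate}[\upshape(a)]
\item If $|G|\leq M$ on a continuum of diameter at least $a$, then $|G|\leq2M$ and $|G'|\leq Ck^2M/a$ on its $a/(Ck^2)$-neighborhood.
\item On a round disk of radius $a$, we have $\sup|G|\leq Ck^4a^{-2}\int|G|$.
\item Each component $X$ of $\{|G|\leq t\}$ has connected complement and contains a zero of $G$. If $X\subset\D_a$, any two of its points can be joined in $X$ by a path of length at most $Cka$.
\item If moreover $X$ contains a disk of radius $b$ on which $|G|\leq t'<t$, then $X$ contains at least $\log(t/t')/\log(2a/b)$ zeros of $G$, counted with multiplicity.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g$ be the Green function, with pole at infinity, of the unbounded component of the complement of the continuum. The maximum principle gives $|G|\leq Me^{kg}$. At distance $s\leq a$ from the continuum, Beurling's estimate gives $g\leq C\sqrt{s/a}$. The bound on $G'$ follows from Cauchy's formula.

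(b) By (a), $|G|$ is at least half its supremum within distance $a/(Ck^2)$ of a point where the supremum is attained.

(c) The first assertion follows from the maximum principle. The set $\partial X$ is connected and lies on a real algebraic curve of degree at most $2k$. By Crofton's formula its length is at most $Cka$. Every point of $X$ is joined to $\partial X$ by a segment in $X$ of length at most $2a$.

(d) Uniformize the component of $\{|G|<t\}$ that contains the disk, sending $0$ to the center of the disk. Then $G/t$ becomes a Blaschke product, of some degree $n$. By the Schwarz lemma, its modulus is at most $t'/t$ on the circle of radius $b/(2a)$. By Jensen's formula, the mean of the logarithm of its modulus on this circle is at least $n\log(b/2a)$.
\end{proof}

\section{Open questions}

Part (1) is proved only for bounded type. For other rotation numbers, \cite{DLZ} define a substitute for $I_{d-1}$ by taking limits of bounded type parameters.

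\begin{enumerate}
\item For every Bruno number, does this set contain all the maximizers?
\end{enumerate}

Part (2) is an upper bound. By \eqref{eq:sym}, it gives the maximum up to a bounded factor as long as $B((d-1)\theta)-B(\theta)$ stays bounded above. We have not proved a matching lower bound for the other rotation numbers.

\begin{enumerate}[resume]
\item Is $\log\max_{\cP[\theta]}\rad+B(\theta)/(d-1)$ bounded on the set of Bruno numbers?
\end{enumerate}

For rational maps we made no attempt to optimize the coefficient $\kappa/m$ in \eqref{eq:final}. The count of critical values suggests the following.

\begin{enumerate}[resume]
\item On a compact family of rational maps of degree $d$ with an indifferent fixed point, is the conformal radius at most $Ce^{-B(\theta)/(2d-2)}$?
\end{enumerate}

\end{document}
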